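\documentclass[12pt,oneside]{amsart}

\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\numberwithin{equation}{section}

\title{K3 surfaces of odd genus as fibers of Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thmb}{Theorem}
\newtheorem{cor}[thmb]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\OOO}{\mathscr{O}}
\newcommand{\LLL}{\mathscr{L}}
\newcommand{\PPP}{\mathscr{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\HH}{\mathrm{H}}

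\begin{document}

\begin{abstract}
We prove that a very general polarised K3 surface of odd genus $g\geq 15$ is a fiber of a Calabi--Yau threefold if and only if $g\leq 39$ or $g=45$. The threefolds have Picard number $2$. They are obtained by smoothing a union of two rational threefolds, each of which carries a pencil of K3 surfaces with a double fiber.
\end{abstract}

\maketitle

\section*{Introduction}

Let $Z$ be a Calabi--Yau threefold with a fibration $Z\longrightarrow\PP^1$ into K3 surfaces. The basic invariant of such a fibration is the Picard lattice of a very general fiber. In the simplest case this lattice is generated by one ample class of degree $2g-2$, and the fibration defines a rational curve in the moduli space $\cF_g$ of polarised K3 surfaces of genus $g$. The question of which genera occur arises in the study of heterotic--type II duality (see \cite{KKRS}, \cite{EW}). Only finitely many do, because fibered Calabi--Yau threefolds are bounded \cite{EFGMS}. We consider the problem for K3 surfaces with general moduli: \emph{for which $g$ is a very general point of $\cF_g$ a fiber of a Calabi--Yau threefold?}

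If $g\leq 10$ or $g=12$, the answer is positive. In these genera a general K3 surface is an anticanonical divisor of a Fano threefold (see \cite{Mukai}, \cite{IP}), and one takes a quadratic base change of an anticanonical pencil. The two-parameter families studied in \cite{DPS} lie in the same range.

For some larger $g$ the space $\cF_g$ is known to be unirational, for instance for $g=22$ \cite{FV22} and, very recently, for $g=15$ and $21$ \cite{Meng15}, \cite{Meng21}. Such results do not produce Calabi--Yau threefolds. For that one needs a family whose Hodge bundle has degree $2$, whereas a pencil of zero loci of sections of a vector bundle has Hodge degree equal to the rank of the bundle.

In the opposite direction, Gritsenko, Hulek and Sankaran \cite[Theorem 1]{GHS} proved that $\cF_g$ has non-negative Kodaira dimension for $g\geq 41$, $g\neq 42,45,46,48$. For these $g$ the answer is negative. We show that for odd $g\geq 15$ there is no other obstruction.

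\begin{thmb}
\label{thm-A}
Let $g$ be an odd integer with $15\leq g\leq 39$, or let $g=45$. Then for a general $(F,H)\in\cF_g$ there exists a morphism $\pi\colon Z\longrightarrow\PP^1$ such that
\begin{enumerate}
\item $Z$ is a smooth projective simply connected threefold with $K_Z\sim 0$,
\item $Z$ has Picard number $2$, and all fibers of $\pi$ are integral,
\item $F$ is a fiber of $\pi$, and $H$ extends to a line bundle on $Z$.
\end{enumerate}
\end{thmb}

\begin{cor}
\label{cor-B}
Let $g\geq 15$ be odd. A very general K3 surface of genus $g$ is a fiber of a K3 fibration on a Calabi--Yau threefold if and only if $g\leq 39$ or $g=45$.
\end{cor}

For example, a general K3 surface of degree $88$ is a fiber of a Calabi--Yau threefold with Hodge numbers $(h^{1,1},h^{2,1})=(2,18)$, see Remark \ref{rem-hodge}. We do not settle the genera $11$ and $13$, nor the even genera: the proof specialises to a $16$-nodal Kummer surface, which forces $g$ to be odd.

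The construction combines two familiar ideas. The first is Halphen's: an anticanonical divisor may be rigid while its double moves. We apply it to a Nikulin surface in a Fano threefold. Nikulin surfaces were used to produce rational curves in moduli spaces of curves in \cite{FV12}, and they appear in the quintic del Pezzo threefold in \cite{Verra}. The second is the smoothing of two threefolds glued along a K3 surface \cite{KN}, \cite{Tyurin}, which we carry out over a twisted curve in the sense of \cite{AV}.

The proof takes several steps. In \S\ref{sec-1} we recall the results that we use. In \S\ref{sec-2}, Proposition \ref{prop-smoothing}, we reduce the theorem to the construction of a suitable family of surfaces over $\PP(1,2)$. In \S\ref{sec-3} we introduce the Kummer surfaces that serve as its special fiber. In \S\ref{sec-4} we construct the family from a Fano threefold and a curve, and in \S\S\ref{sec-5}--\ref{sec-6} we find these for each $g$. Finally, in \S\ref{sec-7} we check the transversality needed for the smoothing, and prove Theorem \ref{thm-A} and Corollary \ref{cor-B}.

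\section{Preliminaries}
\label{sec-1}

We work over $\CC$. A \emph{Calabi--Yau threefold} is a smooth projective simply connected threefold with trivial canonical class. A \emph{root} on a K3 surface is a divisor class of square $-2$.

\begin{proposition}[\cite{SD}]
\label{prop-SD}
Let $M$ be a nef class on a K3 surface.
\begin{enumerate}
\item If $M$ is primitive and $M^2=0$, then $|M|$ is an elliptic pencil.
\item If $M^2>0$ and $D\cdot M\geq2$ for all elliptic curves $D$, then $|M|$ is base-point free and its general member is smooth and irreducible.
\item If $M^2\in\{4,6,10\}$ and $D\cdot M\geq3$ for all elliptic curves $D$, then $|M|$ embeds the surface obtained by contracting the curves orthogonal to $M$.
\end{enumerate}
\end{proposition}

\begin{proposition}[\cite{KL}]
\label{prop-KL}
Let $M$ be a primitive effective class on a K3 surface with $M^2\geq0$. If $D\cdot M\geq-1$ for every effective root $D$, then $\HH^1(M)=0$.
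\end{proposition}

Let $\pi\colon\cZ\longrightarrow\cB$ be a flat projective family of reduced local complete intersection surfaces over a Deligne--Mumford stack, and let $H$ be a relatively ample line bundle. Consider the Atiyah extension, whose class is $c_1(H)$,
\[
0\longrightarrow\Omega_{\cZ/\cB}\longrightarrow\PPP\longrightarrow\OOO_\cZ\longrightarrow0,
\qquad\text{and put}\quad \TT=R\pi_*R\mathscr{H}\!om(\PPP,\OOO_\cZ).
\]
The complex $\TT$ is perfect and commutes with base change. Given a square-zero thickening of $\cB$ with ideal $I$, the obstruction to extending $(\cZ,H)$ lies in $\HH^2(\TT\otimes I)$, and the extensions form a torsor under $\HH^1(\TT\otimes I)$, see \cite{Illusie}.

Let $\cB$ be a point and let $\cZ=V$ be a K3 surface with nodes. Then $\HH^2(\TT)=0$. The space $\mathrm{Def}_V=\HH^1(\TT)$ has dimension $19$ and maps onto the sum $\bigoplus_z T^1_z$ of the one-dimensional deformation spaces of the nodes, see \cite{BW}.

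\section{Smoothing}
\label{sec-2}

Let $(V,H)$ be a nodal K3 surface with a primitive polarisation of genus $g$, and let $\iota$ be a symplectic involution of $(V,H)$ that fixes no node. Denote by $E\subset\mathrm{Def}_V$ the $(-1)$-eigenspace of $\iota$. Let $\cB$ be the stack $\PP(1,2)$ and let $o\in\cB$ be the stacky point. Near $o$ we have the chart $[\mathbb{A}^1_\tau/\pm1]$, and $T_\cB=\OOO(3o)$.

\begin{defin}
\label{def-half}
A \emph{half-fibration} with centre $V$ is a flat projective morphism $\pi\colon\cX\longrightarrow\cB$ with a relatively ample line bundle $H$, such that
\begin{enumerate}
\item $\cX$ is a smooth three-dimensional stack and all fibers of $\pi$ are integral,
\item the polarised fiber over $o$ is $\cS=[V/\iota]$, and $K_\cX\sim-\cS$,
\item $\HH^i(\OOO_\cX)=0$ for $i>0$, and $b_2(\cX)=2$.
\end{enumerate}
Its \emph{direction} is the Kodaira--Spencer class $\ell\in E$ of the family at $\tau=0$.
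\end{defin}

We denote by $I(\cX)\subset E$ the image of the restriction map $\HH^1(\cB,\TT(-o))\longrightarrow E$. Suppose that $\cX$ moves in a family of half-fibrations $\cX_t$ with the same centre. Near $o$ the classifying map has the form $\tau\ell(t)+O(\tau^2)$. Differentiating in $t$ shows that $I(\cX)$ contains the derivative of the direction $\ell(t)$.

\begin{lem}
\label{lem-vanishing}
For a half-fibration, $\HH^2(\cB,\TT(-o))=0$.
\end{lem}
\begin{proof}
This group is $\mathrm{Ext}^2(\PPP,K_\cX)$, which is dual to $\HH^1(\PPP)$. Since $\HH^1(\OOO_\cX)=0$, it is enough to show that $c_1(H)$ spans $\HH^1(\Omega_{\cX/\cB})$. Consider the sequence
\[
0\longrightarrow\OOO_\cX(-3\cS)\longrightarrow\Omega_\cX\longrightarrow\Omega_{\cX/\cB}\longrightarrow0.
\]
The group $\HH^2(\OOO_\cX(-3\cS))$ is dual to $\HH^1(\OOO_\cX(2\cS))$, which vanishes because $\HH^1(\OOO_\cX)=\HH^1(\OOO_V)=0$. So $\HH^1(\Omega_\cX)$ maps onto $\HH^1(\Omega_{\cX/\cB})$. By Hodge theory $\HH^1(\Omega_\cX)$ is spanned by $c_1(H)$ and $c_1(\cS)$, and the second class comes from $\cB$.
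\end{proof}

\begin{proposition}
\label{prop-smoothing}
Let $\cX$ be a half-fibration whose direction has non-zero image in $T^1_z$ for every node $z\in V$. Let $\sigma$ be an automorphism of $(V,H)$ commuting with $\iota$, and suppose that
\[
I(\cX)+\sigma I(\cX)=E.
\]
Then the conclusion of Theorem \ref{thm-A} holds in genus $g$.
\end{proposition}
\begin{proof}
Take a second copy $\cX'\longrightarrow\cB'$ and glue it to $\cX$ along $\cS$ by means of $\sigma$. We obtain a flat family $\cZ_0$ over $\cB_0=\cB\cup\cB'$. The two bundles $H$ glue, possibly after twisting one of them by $\cS$. The curve $\cB_0$ has a smoothing $\widehat\cB$ over $\CC[[\varepsilon]]$ with local chart $[\{\tau\tau'=\varepsilon\}/\pm1]$ and generic fiber $\PP^1$.

\emph{Extension of the family.} By Lemma \ref{lem-vanishing}, the map $\HH^1(\cB,\TT)\longrightarrow\HH^1(o,\TT)$ is surjective and $\HH^2(\cB,\TT)=0$. The Mayer--Vietoris sequence gives $\HH^2(\cB_0,\TT)=0$. Hence $(\cZ_0,H)$ extends to all orders in $\varepsilon$. By Grothendieck's existence theorem (see \cite[Appendix]{AV}) it extends to a polarised family $\cZ\longrightarrow\widehat\cB$. Let $\pi\colon Z\longrightarrow\PP^1$ be its geometric generic fiber over $\CC[[\varepsilon]]$. We identify the algebraic closure of $\CC((\varepsilon))$ with $\CC$.

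\emph{Smoothness.} The morphism $\cZ\longrightarrow\operatorname{Spec}\CC[[\varepsilon]]$ is proper, and it is smooth along $\cZ_0\setminus\cS$. The morphism $\cZ\longrightarrow\widehat\cB$ is smooth at the smooth points of $V$. Near a node, $\cZ$ has an equation $y_1^2+y_2^2+y_3^2=\phi(\tau,\tau')$, where $\phi=c\tau+c'\tau'+\cdots$ and $cc'\neq0$. At a singular point of $Z$ we would have
\[
\phi=\tau\,\partial_\tau\phi-\tau'\partial_{\tau'}\phi=0.
\]
These two functions have independent linear parts, so they vanish together only at the origin. Thus $Z$ is smooth.

The dualising sheaf of $\cZ_0$ is trivial, and $\HH^1(\OOO_{\cZ_0})=\HH^2(\OOO_{\cZ_0})=0$. Hence the same holds for $Z$. The fibers of $\pi$ are integral, and a general one is a K3 surface of genus $g$. In particular $Z$ is simply connected.

\emph{Moduli of the fibers.} Choose a section $\Sigma$ of $\widehat\cB$ that meets $\cB\setminus\{o\}$, and put $\LLL=\OOO(\cB'-\Sigma)$. This line bundle restricts to $\OOO(-o)$ on both components of $\cB_0$, and to $\OOO(-1)$ on the generic fiber. By Lemma \ref{lem-vanishing} we have an exact sequence
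\[
\HH^1(\cB,\TT(-o))\oplus\HH^1(\cB',\TT(-o))\longrightarrow E\longrightarrow\HH^2(\cB_0,\TT\otimes\LLL)\longrightarrow0.
\]
The first map is surjective by assumption. Semicontinuity gives
\[
\HH^2(\PP^1,\TT)=\HH^2(\PP^1,\TT(-1))=0.
\]
So the deformations of $(Z,H)$ over $\PP^1$ are unobstructed, and they map submersively to the deformations of a smooth polarised fiber. Therefore a general point of $\cF_g$ is a fiber of a deformation of $Z$. Some deformation has a fiber of Picard number $1$. Since its fibers are integral, it has Picard number $2$. As $h^{2,0}=0$, so do all the others.
\end{proof}

\section{Kummer surfaces}
\label{sec-3}

Write $g=2n+1$. Let $(A,\Theta)$ be a very general abelian surface with a polarisation of type $(1,n)$. Choose a basis $u,u',w,w'$ of $\HH_1(A,\ZZ)$ such that the spans of $u,u'$ and of $w,w'$ are orthogonal for the Riemann form, and
\[
\big(\langle u,u'\rangle,\langle w,w'\rangle\big)=
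\begin{cases}
(1,n),&\text{if } g\neq45,\\
(n,1),&\text{if } g=45.
\end{cases}
\]
The surface $V=A/\pm1$ has $16$ nodes. The class $2\Theta$ descends to a primitive polarisation $H$ on $V$ with $H^2=2g-2$. The group $A[2]$ acts on $(V,H)$ by translations. Let $\iota$ be the translation by $\alpha=u/2$, and let $W\subset A[2]$ be generated by $w/2$ and $w'/2$.

The kernel of $\mathrm{Def}_V\longrightarrow\bigoplus T^1_z$ consists of the deformations of $(A,\Theta)$, on which $A[2]$ acts trivially. The target is the regular representation. So $E$ is the $\iota$-anti-invariant part of $\bigoplus T^1_z$, and
\begin{equation}
\label{eq-characters}
E=\bigoplus_{\chi(\alpha)=-1}E_\chi,\qquad\dim E_\chi=1,
\end{equation}
where $\chi$ runs over eight characters of $A[2]$.

The quotient $V/\iota$ is the Kummer surface of $A'=A/\langle\alpha\rangle$. Let $\widehat S$ be its minimal resolution, with exceptional curves $N_z$, $z\in A'[2]$. Eight of them come from the fixed points of $\iota$. We call them $R_1,\dots,R_8$, where $R_1,\dots,R_4$ lie over $u/4+W$ and $R_5,\dots,R_8$ over $u/4+u'/2+W$. We take $R_1$ over $u/4$ and $R_5$ over $u/4+u'/2$. The other eight curves, denoted $\Gamma_j$, come from the nodes of $V$. Let $J$ be the set of the four nodes coming from $W$, and let $\Gamma_J=\sum_{j\in J}\Gamma_j$.

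Let $S$ be the eight-nodal surface obtained from $\widehat S$ by contracting the $\Gamma_j$. The blow-up of $V$ at the fixed points of $\iota$ is a double cover of $S$ branched along $R=\sum R_i$. So $R\sim2e$ for a Cartier class $e$ on $S$, with $e^2=-4$ and $e\cdot R_i=-1$.

The class $2\Theta$ descends to a class $\Theta'$ on $A'$. It generates $\mathrm{NS}(A')$ if $g\neq45$, and is twice a generator if $g=45$. Let $L$ be the corresponding $\mathbb{Q}$-class on $\widehat S$, so that $L^2=g-1$. We use the standard description of the Picard group (see \cite{Nikulin}, \cite[\S4.7]{BL}). A class
\[
D=xL+\sum c_zN_z
\]
is integral if and only if $x\Theta'$ is integral, $c_z\in\frac12\ZZ$, and $z\mapsto2c_z \bmod 2$ is a polynomial of degree at most $2$ on $A'[2]$ with polar form $x\Theta'\bmod2$. We write $x=x(D)$, and put $K=\{D : x(D)=0\}$. For $k\in K\otimes\mathbb{Q}$ we put $|k|^2=-k^2=2\sum c_z^2$. We shall use the following consequences.

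\begin{itemize}
\item For $k\in K$ the non-integral coefficients form the empty set, an affine hyperplane, or all of $A'[2]$. In particular, $0$, $4$ or $8$ of them belong to the $R_i$. The only roots in $K$ are the $\pm N_z$.
\item If $g\neq45$, then $x(D)\in\ZZ$. If $g=45$, then $x(D)\in\frac12\ZZ$. When $x(D)\notin\ZZ$, there are $6$ or $10$ non-integral coefficients, with a positive even number of them among the $R_i$ and among the $\Gamma_j$.
\end{itemize}
Every irreducible curve $D$ other than the $N_z$ has $x(D)>0$. If $x(D)=x$ and $x(M)=y$, then
\begin{equation}
\label{eq-main}
2xy\,(D\cdot M)=y^2D^2+x^2M^2+|yD-xM|^2.
\end{equation}

\begin{remark}
\label{rem-split}
Let $M$ be an effective divisor with $M\cdot N_z\geq0$ for all $z$. Write $M=D_1+\dots+D_m+N$, where the $D_i$ are irreducible curves with $x(D_i)>0$ and $N$ is supported on the $N_z$. Then
\[
(D_1+\dots+D_m)^2\leq M^2-|N|^2.
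\]
If $m=1$, the left side is at least $-2$. If $m=2$ and $D_1\neq D_2$, it is at least $-4$, with equality only for two disjoint $(-2)$-curves.
\end{remark}

For each $g$ we define classes on $S$ by
\[
h=L-\tfrac12\sum a_iR_i,\qquad C=rh-e,
\]
with $a_i$ and $r$ taken from Table \ref{table}. The class $h$ is integral by the description above, and $h\cdot R_i=a_i$. The threefolds $Y$ in the table will be constructed in \S\S\ref{sec-5}--\ref{sec-6}. Here $Q$ is the smooth quadric, $V_5$ is the quintic del Pezzo threefold, and $V_{16},V_{18},V_{22}$ are prime Fano threefolds of index $1$.

\begin{table}[ht]
\[
\begin{array}{c|c|c|c|c|c|c}
g&(a_1,\dots,a_8)&h^2&r&Y&C^2&h^{2,1}(Z)\\ \hline
15&(2,2,2,2,1,1,1,1)&4&4&\PP^3&12&26\\
19&(2,2,2,2,3,1,1,1)&4&4&\PP^3&4&18\\
17&(2,2,2,2,1,1,1,1)&6&3&Q&14&28\\
23&(4,2,2,2,1,1,1,1)&6&3&Q&8&22\\
21&(2,2,2,2,1,1,1,1)&10&2&V_5&12&26\\
25&(2,2,2,2,3,1,1,1)&10&2&V_5&8&22\\
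27&(4,2,2,2,1,1,1,1)&10&2&V_5&8&22\\
31&(4,2,2,2,3,1,1,1)&10&2&V_5&4&18\\
37&(6,2,2,2,1,1,1,1)&10&2&V_5&4&18\\ \hline
33&(2,2,2,2,1,1,1,1)&22&1&V_{22}&6&20\\
39&(4,2,2,2,1,1,1,1)&22&1&V_{22}&4&18\\
29&(2,2,2,2,1,1,1,1)&18&1&V_{18}&2&20\\
35&(4,2,2,2,1,1,1,1)&18&1&V_{18}&0&18\\
45&(7,1,1,1,1,1,1,1)&16&1&V_{16}&-2&18
\end{array}
\]
\caption{}
\label{table}
\end{table}

\section{Halphen pencils}
\label{sec-4}

\begin{proposition}
\label{prop-pencil}
Suppose that $S$ is an anticanonical divisor of a smooth Fano threefold $Y$ of index $r$ and Picard number $1$, whose ample generator restricts to $h$. Let $s\in\HH^0(S,C)$ define a smooth irreducible curve that avoids the nodes. Then $(Y,s)$ determines a half-fibration with centre $V$. The image of its direction in $T^1_z$ is $\mu_z\,s(z)$, where $\mu_z\neq0$ does not depend on $s$.
\end{proposition}
\begin{proof}
Let $X$ be the blow-up of $Y$ along the curve $s=0$. The strict transform of $S$ is isomorphic to $S$. We have $K_X\sim-S$, and $s$ identifies $\OOO_S(S)$ with $\OOO_S(e)$. The restriction $\operatorname{Pic}X\longrightarrow\operatorname{Pic}S$ is injective with image $\ZZ h+\ZZ e$.

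Neither $e$ nor $-e$ is effective, so $\HH^1(S,e)=0$ by Riemann--Roch. Hence $\HH^1(X,\OOO_X(S))=0$, and a fixed equation of $R$ lifts to a section $G\in\HH^0(X,\OOO_X(2S))$. Let $f$ be the equation of $S$, and put
\[
F_t=\{G=tf^2\},\qquad t\in\mathbb{A}^1.
\]
We have $F_t\cap S=R$ as schemes. So $F_t$ is smooth along $R$, and $R_i^2=S\cdot R_i=-1$ on $F_t$. A component of $F_t$ cuts out on $S$ a non-zero subdivisor of $R$ with class in $\ZZ h+\ZZ e$. The only such subdivisor is $R$ itself, so $F_t$ is integral.

To extend the family over $t=\infty$, put $t=\tau^{-2}$ and consider the surfaces
\[
\{v^2=G,\ f=\tau v\}
\]
in the total space of $\OOO_X(S)$, where $v$ is the fiber coordinate. They form a flat family over $\mathbb{A}^1_\tau$ with the involution $(v,\tau)\mapsto(-v,-\tau)$. For $\tau\neq0$ the fiber is $F_t$. For $\tau=0$ it is the blow-up of $V$ at the fixed points of $\iota$. We thus get a family over $\cB$. Its total space is smooth: outside $v=0$ it is isomorphic to $X\setminus R$, and along $v=0$ its fibers are smooth.

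Each $R_i$ gives a $(-1)$-curve in every fiber. Contract these eight families of curves to obtain a smooth stack $\cX\longrightarrow\cB$. The line bundle $h+\sum a_iR_i$ descends to a line bundle $H$ on $\cX$, which restricts to the given polarisation of $V$. It is positive on every curve in $F_t$ other than the $R_i$. Indeed, $h$ vanishes only on the fibers of $X\longrightarrow Y$, and such a fiber in $F_t$ meets $F_t\cap S=R$. Since $H^2=2g-2$ on the fibers, $H$ is relatively ample by the Nakai criterion.

The stack $\cX$ is isomorphic to $X$ outside finitely many rational curves. Hence $K_\cX\sim-\cS$, $b_2(\cX)=2$ and $\HH^i(\OOO_\cX)=0$ for $i>0$. So $\cX$ is a half-fibration.

Finally, let $f_Y$ be the equation of $S$ in $Y$. Then $f_Y=f\tilde s$, where the equation $\tilde s$ of the exceptional divisor restricts to $s$ on $S$. Near a node $z$ the family is given in $Y$ by $f_Y=\tau v\tilde s$. Its class in $T^1_z$ is therefore $v(z)s(z)$, and $v(z)\neq0$.
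\end{proof}

\section{Models of index at least $2$}
\label{sec-5}

\begin{lem}
\label{lem-embed}
Let $h'=L-\frac12\sum a_i'R_i$ be an integral class with all $a'_i>0$ and $h'^2\geq4$. If $g=45$, assume that all $a'_i$ are odd. Then $h'$ is ample on $S$. If $h'^2=4$, it embeds $S$ as a quartic in $\PP^3$. If $g\neq45$ and $h'^2=6$ or $10$, it embeds $S$ as an anticanonical divisor in $Q$ or $V_5$ respectively.
\end{lem}
\begin{proof}
Let $D$ be an integral class with $x=x(D)>0$, not proportional to $h'$. Then $|D-xh'|^2\geq2$. This is clear for $x\in\ZZ$. Otherwise each $R_i$ contributes at least $1/8$, and two of the $\Gamma_j$ contribute at least $1/2$ each. By \eqref{eq-main},
\begin{equation}
\label{eq-degree}
D\cdot h'\geq\frac{x\,h'^2}{2}+\frac{D^2+2}{2x}.
\end{equation}
So $h'$ is ample on $S$ and elliptic curves have degree at least $3$. Proposition \ref{prop-SD} gives the embeddings in projective space.

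Let $g\neq45$. Then $S$ lies on no quadric of rank at most $4$. Otherwise $h'$ would be a sum of two moving classes and an effective class, whereas $x(h')=1$. This settles the case $h'^2=6$.

If $h'^2=10$, then \eqref{eq-degree} excludes moving curves of degree at most $5$. By \cite{SD}, a smooth hyperplane section is neither trigonal nor a plane quintic. Hence $S$ is a Gushel--Mukai surface \cite[\S2]{DK}: it is a quadric section of a canonically determined three-dimensional linear section $Y$ of the cone over $\mathrm{Gr}(2,5)$. Suppose that $Y$ is singular or contains the vertex. Then $Y$ lies in a Schubert hyperplane, since these form the dual variety of $\mathrm{Gr}(2,5)$, which has codimension $3$. On such a hyperplane one of the Pl\"ucker quadrics has rank $4$, a contradiction. So $Y\simeq V_5$.
\end{proof}

\begin{proposition}
\label{prop-high}
Suppose that $r\geq2$ in Table \ref{table}. Then $|C|$ is base-point free with smooth irreducible general member, and the four nodes in $J$ impose independent conditions on it.
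\end{proposition}
\begin{proof}
We start with an observation for $r=4$. Let $k\in K$. A coefficient $0$, $-\frac12$ or $\frac12$ of $R_i$ in $k$ contributes $\frac12$, $\frac92$ or $\frac{25}2$ to $|4k+e|^2$, and any other value contributes at least $\frac{49}2$. So
\begin{itemize}
\item[$(*)$] the $R_i$ contribute at least $28$ in total, unless the $R$-part of $k$ is zero or equals $-\frac12\sum_{i\in U}R_i$ with $|U|=4$.
\end{itemize}

Let $D$ be a class with $x=x(D)>0$ and $D^2\in\{-2,0\}$. If $x=1$, write $D=h+k$ with $0\neq k\in K$. Then $|rD-C|^2=|rk+e|^2$ is at least $4$ for $r=2$, greater than $4$ for $r=3$, and at least $28$ for $r=4$. For the last bound, note that in the exceptional cases of $(*)$ the $\Gamma_j$ contribute at least $32$. If $r=4$ and $x=2$, then $|4D-2C|^2\geq16$. Moreover $C^2\geq4$, and $C^2\geq8$ when $r=3$. Now \eqref{eq-main} gives, for all $x$, that $D\cdot C\geq0$ if $D^2=-2$, and $D\cdot C\geq2$ if $D^2=0$. Since $C\cdot R_i>0$, the first claim follows from Proposition \ref{prop-SD}.

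Put $M=C-\Gamma_J$. We must show that $\HH^1(\widehat S,M)=0$. The class $M$ is primitive, $M^2=C^2-8$, and $M\cdot N_z\geq0$ for all $z$. For a root $D$ we have the following estimates.
\begin{enumerate}
\item[(a)] If $x(D)=r/2$, then $|2D-M|^2\geq4$, because every $R_i$ has a non-integral coefficient in $2D-M$.
\item[(b)] If $r=3$ and $D=h+k$, then $|3D-M|^2=|3k+e+\Gamma_J|^2>6$. Indeed, twelve coefficients are non-zero, and equality would force $k=-\Gamma_J/2\notin K$.
\item[(c)] If $r=4$ and $D=h+k$, then $|4D-M|^2=|4k+e+\Gamma_J|^2\geq36$. Indeed, the $\Gamma_j$ with $j\in J$ contribute at least $8$, so only the exceptions in $(*)$ remain. In the first, $|k|^2=6$ and $|4k+\Gamma_J|\geq4\sqrt6-\sqrt8>6$. The second is impossible, since it gives $D^2\leq4-\sum_Ua_i-4\leq-4$.
\end{enumerate}
Suppose that $M^2\geq0$. Then \eqref{eq-main} gives $D\cdot M>-2$ for every effective root: directly if $x(D)>r/2$, and by (a)--(c) if $0<x(D)\leq r/2$. So Proposition \ref{prop-KL} applies.

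In the remaining cases $g=19,31,37$ we have $M^2=-4$ and $r\in\{2,4\}$. It suffices to show that $M$ is not effective. Suppose that $M=D_1+\dots+D_m+N$ as in Remark \ref{rem-split}. Then $m\geq2$. If $r=4$, estimates (c) and (a) give $D_i\cdot M\geq0$ when $x(D_i)=1$, and $D_i\cdot M\geq-2$ when $x(D_i)=2$. So $m\geq3$ would imply $M^2\geq-2$. Hence $m=2$ for both values of $r$.

Since $(M-N)\cdot R_i$ is odd, $D_1\neq D_2$. Thus $N=0$, and $D_1,D_2$ are disjoint roots with $D_i\cdot M=-2$. It follows that $x(D_1)=r/2$ and that equality holds in (a). Therefore
\[
D_1=\tfrac r2\,h-\tfrac12\Big(\sum_{i\in U}R_i+\Gamma_J\Big)
\]
for some $U$, and integrality forces $U=\{1,2,3,4\}$ or $\{5,6,7,8\}$. The equation $D_1^2=-2$ becomes $\sum_Ua_i=7$ for $g=19$, and $\sum_Ua_i=8$ for $g=31,37$. Both contradict Table \ref{table}.
\end{proof}

\section{Models of index $1$}
\label{sec-6}

Now let $r=1$, so that $h\cdot R_5=1$. We construct $Y$ by inverting Iskovskikh's double projection from the line $R_5$ (cf. \cite[\S4.3]{IP}). Put
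\[
h_1=h-2R_5,\qquad B=(r_1-1)h_1-R_5,
\]
where $r_1=2,3,4$ for $h^2=22,18,16$ respectively. Then $h_1^2=10,6,4$ and $B^2=-2,2,4$. By Lemma \ref{lem-embed}, the class $h_1$ embeds $S$ as an anticanonical divisor in $Y_1=V_5,\ Q,\ \PP^3$, which has index $r_1$.

\begin{lem}
\label{lem-C}
A general member of $|C|$ is smooth, irreducible and avoids the nodes. If $g\neq45$, any $C^2/2+2$ nodes impose independent conditions on $|C|$.
\end{lem}
\begin{proof}
Let $g\neq45$. For $D$ not proportional to $C$ and with $x=x(D)>0$, formula \eqref{eq-main} gives $2x\,D\cdot C\geq D^2+x^2C^2+2$. So Proposition \ref{prop-SD} applies, and $h^0(C)=C^2/2+2$. Subtracting this many of the $\Gamma_j$ from $C$ gives a class of square $-4$ with $x=1$. It is not effective by Remark \ref{rem-split}.

Let $g=45$. Then $C=L-4R_1-R_2-\dots-R_8$ is an effective root. Apply Remark \ref{rem-split} to $C$. If $m=1$, then $N=0$ and we are done. Otherwise $m=2$ and $x(D_1)=x(D_2)=\frac12$. The curves $D_1,D_2$ have the same non-integral coefficients, so there are two curves $\Gamma_j$ that meet both of them. These $\Gamma_j$ occur in $N$. Hence $(D_1+D_2)^2\leq-6$, and $D_1=D_2$ is a root. This means that $\sum_z(D_1\cdot N_z)^2=26$. On the other hand, $D_1\cdot R_1\geq4$, all $D_1\cdot R_i\geq1$, and an even number of these eight integers are odd. So the $R_i$ alone contribute at least $26$ to the sum, and the $\Gamma_j$ contribute at least $2$, a contradiction.
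\end{proof}

\begin{lem}
\label{lem-B}
A general member of $|B|$ is smooth, irreducible and avoids the nodes. If $r_1=3$, no member passes through all four nodes in $J$. If $r_1=4$, no member passes through all eight nodes.
\end{lem}
\begin{proof}
We have $B\cdot R_i>0$ for all $i$. If $r_1=2$, then $B$ is a root with $x(B)=1$, and it is irreducible by Remark \ref{rem-split}. In the other cases let $D$ be a curve with $x=x(D)>0$ and $D^2\in\{-2,0\}$.

\emph{The case $r_1=3$.} If $x=1$, then $2D-B\in R_5+2K$. This vector is not $\pm R_5$, because $h_1^2=6$ and $(h_1-R_5)^2=-6$. Hence $|2D-B|^2>2$. Now \eqref{eq-main} gives, for all $x$, that $D\cdot B\geq0$ if $D^2=-2$, and $D\cdot B\geq2$ if $D^2=0$. So Proposition \ref{prop-SD} applies.

Suppose that $B-\Gamma_J$, which has square $-6$, is effective. By Remark \ref{rem-split} it has the form $2D_1+N$. Then $R_5+\Gamma_J+N\in2K$, so $N$ has at least three components. This gives $4D_1^2\leq-12$, which is impossible.

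\emph{The case $r_1=4$, that is $g=45$.} Write $D=xh_1+cR_5+k'$, where $k'\in K\otimes\mathbb{Q}$ is orthogonal to $R_5$, and put $\nu=|k'|^2$. Then $D\cdot R_5=5x-2c$, and \eqref{eq-main} yields
\[
D\cdot B=x+\frac{3(D^2+\nu)}{2x}+\frac{3c^2}{x}+2c\ \geq\ \frac{2x}{3}+\frac{3(D^2+\nu)}{2x}.
\]
If $\nu=0$, then $x,c\in\ZZ$ and $D^2=4x^2+10xc-2c^2$. This is never $0$, and it equals $-2$ only if $33x^2+4$ is a square, so $x\geq3$. If $\nu\neq0$, then $\nu\geq2$ for $x\in\ZZ$, and $\nu\geq15/8$ for $x\notin\ZZ$. It follows that $D\cdot B\geq3$ when $D^2=0$, and that $D\cdot B>0$ when $D^2=-2$ and $x\neq\frac12$.

Let $D^2=-2$ and $x=\frac12$. Then $\sum_z(D\cdot N_z)^2=26$ and $D\cdot B=3\,D\cdot h_1-D\cdot R_5$. So $D\cdot B>0$ unless $D\cdot h_1=1$ and $D\cdot R_5\geq3$. In that case \eqref{eq-degree} is an equality. Then $D\cdot R_i=(h_1\cdot R_i\pm1)/2$ for all $i$, and $D$ meets exactly two $\Gamma_j$, once each. Thus $D\cdot R_5=3$, $D\cdot R_1\in\{3,4\}$, and exactly six of the numbers $D\cdot N_z$ are odd. The sum of their squares is $22$ or $30$, a contradiction.

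Hence $|B|$ embeds $S$ as a quartic with eight nodes. A plane contains at most six of them. Indeed, a reduced plane quartic has at most six singular points, and on a multiple line or conic of a plane section the nodes are cut out by a cubic.
\end{proof}

\begin{proposition}
\label{prop-link}
A general section $b\in\HH^0(S,B)$ determines a Fano threefold $Y\supset S$ as in Proposition \ref{prop-pencil}, with $r=1$. The direction of the resulting half-fibration has image $\mu_z\,b(z)s(z)$ in $T^1_z$, where $\mu_z\neq0$ depends neither on $b$ nor on $s$.
\end{proposition}
\begin{proof}
Let $Y'$ be the blow-up of $Y_1$ along the curve $b=0$. Then $S\in|-K_{Y'}|$ has normal bundle $h-R_5$, which is ample by Lemma \ref{lem-embed}. So $-K_{Y'}$ is nef and big, and all $K$-trivial curves are disjoint from $S$. They do not cover a divisor, because $\operatorname{Pic}Y'\longrightarrow\operatorname{Pic}S$ is injective. Flop them, if there are any. We obtain a smooth threefold $Y^+\supset S$ (see \cite{Kollar}) whose remaining extremal ray is $K$-negative.

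The curve $\{b=0\}+R_5$ is cut out by a member of $|(r_1-1)h_1|$ on $Y_1$. This gives a prime divisor $\Phi\subset Y^+$ with $\Phi|_S=R_5$. Every effective divisor on $Y^+$ restricts to a class with $x\geq0$. Hence $\Phi$ spans a boundary ray of the effective cone, and none of its multiples moves. So the remaining extremal contraction $Y^+\longrightarrow Y$ contracts $\Phi$. We have
\[
K_{Y^+}^2\cdot\Phi=(h-R_5)\cdot R_5=3,
\]
while for a contraction to a point this number is $4$, $2$ or $1$. By \cite{Mori}, $Y^+$ is the blow-up of a smooth curve in a smooth threefold $Y$. The surface $S$ meets each exceptional fiber once and contains none of them, so it embeds in $Y$. Thus $Y$ is a Fano threefold of Picard number $1$ with $S\in|-K_Y|$ and $-K_Y|_S=h$. Its index is $1$ since $h\cdot R_5=1$.

Near the nodes of $S$, the threefold $X$ of Proposition \ref{prop-pencil} is isomorphic to $Y_1$. The equations of $S$ in $Y_1$ and in $X$ differ by a factor that restricts on $S$ to $bs$ divided by a fixed equation of $R_5$. The last claim follows as in Proposition \ref{prop-pencil}.
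\end{proof}

\section{Transversality}
\label{sec-7}

For $r\geq2$ put $B=0$ and $b=1$. For every $g$ in Table \ref{table} and general $(b,s)$ we now have a half-fibration $\cX$ with direction $(\mu_z\,b(z)s(z))_z$. All these coordinates are non-zero. The construction works in families over a dense open set of pairs $(b,s)$. So $I(\cX)$ contains the space $T\subset E$ of the vectors
\[
\big(\mu_z\,(bs'+b's)(z)\big)_z,\qquad s'\in\HH^0(C),\quad b'\in\HH^0(B).
\]

\begin{lem}
\label{lem-block}
If $g\neq45$, the projection $T\longrightarrow\bigoplus_{z\in W}T^1_z$ is surjective. If $g=45$, then $\dim T=4$.
\end{lem}
\begin{proof}
For $r\geq2$ this is Proposition \ref{prop-high}. For $g=33,39$ it follows from Lemma \ref{lem-C}, and for $g=45$ from Lemma \ref{lem-B}.

Let $g=29$ or $35$. By Lemma \ref{lem-B}, the values of $\HH^0(B)$ on $J$ form a hyperplane $\sum_j\lambda_jb'(j)=0$. At least two of the $\lambda_j$ are non-zero, since $|B|$ is base-point free. If the projection is not surjective, then $\sum_j\lambda_jb(j)s'(j)/s(j)=0$ for all $s'$ and general $b$, hence for all $b$. So every $s'/s$ is constant on the support of $\lambda$. This contradicts Lemma \ref{lem-C}.
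\end{proof}

Regard the eight characters in \eqref{eq-characters} as coordinates on $E$. For a set $U$ of characters let $\rho(U)$ be the rank of these coordinates on $T$. The characters form four \emph{pairs} with the same restriction to $W$. The two members of a pair differ in the sign $\chi(u'/2)$.

\begin{lem}
\label{lem-rank}
The function $\rho$ is invariant under the involution that exchanges the members of every pair. Moreover, $\rho(U)\geq|U|/2$ for all $U$.
\end{lem}
\begin{proof}
Our construction is algebraic and depends only on $(A,\Theta,\alpha)$, the class $h$ and the curve $R_5$. Since $A$ is very general and the Siegel space is connected, $\rho$ is invariant under every symplectic automorphism of $\HH_1(A,\ZZ)$ that preserves these data. The transvection $u'\mapsto u'+u$ fixes $\alpha$ and all points of $A'[2]$, and it exchanges the members of every pair. This proves the first claim.

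The function $\rho(U)-|U|/2$ is submodular. So among the sets where it is minimal there is a largest one, $U_0$. This set is invariant under the above automorphisms, and in particular it is a union of pairs. It suffices to show that $\rho(U_0)\geq|U_0|/2$.

Let $g\neq45$. The space $\bigoplus_{z\in W}T^1_z$ is the regular representation of $W$. The projection of $E$ to each of its four eigenlines is a combination of the two coordinates in the corresponding pair. By Lemma \ref{lem-block}, a union of $m$ pairs has rank at least $m$.

Let $g=45$. The transvections $y\mapsto y+\langle y,v\rangle v$ with $v=w_0$ or $v=w_0+u$, where $w_0\in\ZZ w+\ZZ w'$, fix $\alpha$, $R_1$ and $R_5$. So they preserve our data. Given $\chi$ and $w_0$, one of the two choices has $\chi(v/2)=-1$. That transvection multiplies $\chi|_W$ by the character defined by $\langle\,\cdot\,,w_0\rangle$, which is arbitrary. Hence the eight characters are permuted transitively. So $U_0$ is empty or consists of all of them, and we conclude by Lemma \ref{lem-block}.
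\end{proof}

The next argument is a variant of the fact that the affine geometry $\mathrm{AG}(3,2)$ can be realised only in characteristic $2$ (see \cite{Oxley}).

\begin{proposition}
\label{prop-span}
There is a translation $\sigma\in A[2]$ with $T+\sigma T=E$.
\end{proposition}
\begin{proof}
Replace $T$ by a general four-dimensional subspace. This replaces $\rho$ by $\min(\rho,4)$, so Lemma \ref{lem-rank} still holds. The space $T+\sigma T$ is the sum of the projections of $T$ to the two eigenspaces of $\sigma$. So we need a $\sigma$ that divides the eight characters into two bases of $T^*$.

A non-zero $\sigma\in W$ divides them into two unions of two pairs, and all three such partitions occur. Call a choice of one character from each pair a \emph{transversal}, and call it \emph{even} if the product of its signs $\chi(u'/2)$ is $1$. An element $\sigma\in u'/2+W$ divides the characters into an even transversal and its complement, and every even transversal occurs. If an even transversal is a basis, then so is its complement by Lemma \ref{lem-rank}, and we are done.

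Suppose that no $\sigma$ works. Then all even transversals are dependent. Any $m$ pairs have rank at least $m$, so by Rado's theorem (see \cite{Oxley}) some transversal $\phi_1,\dots,\phi_4$ is a basis. Write the partner of $\phi_i$ as $\sum_jm_{ij}\phi_j$. Replacing one or three of the $\phi_i$ by their partners gives an even transversal. Hence
\begin{equation}
\label{eq-triangle}
m_{ii}=0,\qquad m_{ij}m_{jk}m_{ki}+m_{ji}m_{kj}m_{ik}=0
\end{equation}
for distinct $i,j,k$. The failure of the elements of $W$ means that
\begin{equation}
\label{eq-square}
(m_{ik}m_{jl}-m_{il}m_{jk})(m_{ki}m_{lj}-m_{kj}m_{li})=0,\qquad\{i,j,k,l\}=\{1,2,3,4\}.
\end{equation}

Some permutation $p$ has $\prod m_{i,p(i)}\neq0$. Otherwise, by the Frobenius--K\"onig theorem, the matrix has a zero block of size $m\times(5-m)$. This gives $2m-1$ characters of rank $m-1$, contrary to Lemma \ref{lem-rank}. The permutation $p$ has no fixed points.

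By \eqref{eq-square}, the products attached to the $4$-cycle $(i\,k\,j\,l)$ and to its inverse equal, in some order, those attached to $(ik)(jl)$ and $(il)(jk)$. So we may assume that $m_{12}m_{21}m_{34}m_{43}\neq0$. Applying the same remark twice, and transposing the matrix if necessary, we get $m_{23}m_{41}\neq0$, and either $m_{24}m_{31}\neq0$ or $m_{13}m_{42}\neq0$. In the first case apply \eqref{eq-triangle} to the cycles $(123)$ and $(124)$. In the second apply it to $(134)$ and $(234)$. In both cases all off-diagonal entries are non-zero.

Conjugating by a diagonal matrix, we may assume that $m_{j1}=-m_{1j}$. Then the matrix is skew-symmetric by \eqref{eq-triangle}, and the two factors in \eqref{eq-square} coincide. We obtain
\[
m_{12}m_{34}=m_{13}m_{24}=m_{14}m_{23}=-m_{12}m_{34},
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Lemma \ref{lem-embed} and Propositions \ref{prop-pencil}, \ref{prop-high} and \ref{prop-link}, together with Lemma \ref{lem-C}, give a half-fibration $\cX$ whose direction is non-zero at every node and such that $T\subset I(\cX)$. By Proposition \ref{prop-span} it satisfies the assumptions of Proposition \ref{prop-smoothing}.
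\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-B}]
One implication is Theorem \ref{thm-A}. Conversely, suppose that a very general $(F,H)\in\cF_g$ is a fiber of a K3 fibration on a Calabi--Yau threefold $Z$. The base is $\PP^1$. Since $\operatorname{Pic}F=\ZZ H$, the fibration defines a rational map $\PP^1\dashrightarrow\cF_g$. If it were constant, $Z$ would be birational to $F\times\PP^1$, because $F$ has no non-trivial automorphisms. This is impossible. So a rational curve passes through a very general point of $\cF_g$, and $\cF_g$ has negative Kodaira dimension. For odd $g$, \cite[Theorem 1]{GHS} then gives $g\leq39$ or $g=45$.
\end{proof}

\begin{remark}
\label{rem-hodge}
Let $q=h^{1,2}(\cX)$. It is the sum of the genera of the curves blown up in Propositions \ref{prop-pencil} and \ref{prop-link}. The sequences in \S\ref{sec-1} and Lemma \ref{lem-vanishing} give $\chi(\PPP)=q+2$ on $\cX$. Hence $\chi(\cB_0,\TT\otimes\LLL)=-2(q+2)+8$. On $Z$, Riemann--Roch gives $\chi(\PP^1,\TT(-1))=c_3(Z)/2+14$. Therefore $h^{2,1}(Z)=12+2q$, which is the last column of Table \ref{table}.
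\end{remark}

\end{document}
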